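\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\bS}{\mathbf S}
\newcommand{\hn}{\hat n}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{The quantum Heisenberg ferromagnetic chain at low temperature: susceptibility, scaling limit and equation of state}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the nearest-neighbour quantum Heisenberg ferromagnet on $\mathbb Z$ with any fixed spin $s$. We prove that, as $\beta\to\infty$, its spin correlations on the length scale $\beta s^2$ converge to those of Brownian motion on the sphere. This establishes Takahashi's law $\chi\sim\frac23s^4\beta^2$ for the susceptibility and a crossover for chains of length $L\sim\beta$. We also prove the universal equation of state predicted by Nakamura and Takahashi and by Read and Sachdev.
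\end{abstract}

\section{Introduction}

Let $\bS_x=(S_x^1,S_x^2,S_x^3)$, $x\in\mathbb Z$, be quantum spins of a fixed magnitude $s\in\{\frac12,1,\frac32,\dots\}$, and put
\[
h_{xu}=s^2-\bS_x\cdot\bS_u\ge0\quad(x\ne u),\qquad h_x=h_{x,x+1}.
\]
The Hamiltonian of the Heisenberg ferromagnet on a finite interval $\Lambda$, with free boundary conditions, and its magnetization are
\begin{equation}\label{H}
H_\Lambda=\sum_{x,x+1\in\Lambda}h_x,\qquad M_\Lambda=\sum_{x\in\Lambda}S^3_x .
\end{equation}
We write $\la\cdot\ra$ for the Gibbs state at inverse temperature $\beta$. For $\Lambda=\mathbb Z$ this is the limit of the finite-volume states, which exists and is translation invariant (see \cite{Ar,BR}). With $\Lambda=[1,L]$, the partition function, pressure and magnetization in a field $b$ are
\[
Z_L(b)=\Tr e^{-\beta(H_\Lambda-bM_\Lambda)},\quad p(b)=\lim_{L\to\infty}L^{-1}\log Z_L(b),\quad m(\beta,b)=\beta^{-1}p'(b).
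\]
The susceptibility of the infinite chain is $\chi(\beta)=\beta\sum_x\la S^3_0S^3_x\ra$.

The chain is ordered only at zero temperature, and the question is how $\chi$ and the correlation length diverge as $\beta\to\infty$. For classical spins this was answered by Fisher \cite{Fi}. For $s=\frac12$, early extrapolations \cite{BRG,BF} suggested that $\chi$ grows with an exponent smaller than $2$. Numerical solutions of the thermodynamic Bethe equations \cite{TY} and Takahashi's modified spin-wave theory \cite{Ta} then led to the conjecture that, for every $s$, the correlation length is asymptotic to
\begin{equation}\label{xi}
\xi=\beta s^2,\qquad\text{and}\qquad\chi(\beta)\sim\tfrac23s^4\beta^2 .
\end{equation}
A stronger prediction \cite{NT,RS,TNS} says that in fields of order $\beta^{-2}$ the ratio $m/s$ is a universal function of $s^3\beta^2b$, the same as for the classical chain.

Much less is known rigorously. The method of \cite{MS,KT} shows that the correlation length is $O(\beta)$. The classical limit of \cite{Li} requires $s\to\infty$. For fixed $s$, the main low-temperature result concerns the free energy.

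\begin{theorem}[\cite{NaSe}]\label{t:old}
For every $s$, $\ \lim_{\beta\to\infty}(\beta s)^{1/2}p(0)=\zeta(3/2)/(2\sqrt\pi)$.
\end{theorem}

This bounds the energy per bond by $C\beta^{-3/2}$, which guarantees alignment of the spins only up to distances of order $\beta^{3/4}$. The difficulty is that spin waves contribute $\beta^{-1/2}$ to the pressure, whereas (\ref{xi}) is decided by terms of order $\beta^{-1}$.

Free energy asymptotics are also known in dimensions three \cite{CGS} and two \cite{Kl}, and spontaneous magnetization in dimensions $d\ge3$ is the subject of the recent preprint \cite{OA}. For $s=\frac12$ the model is equivalent to the interchange process weighted by $2^{\#\text{cycles}}$ \cite{To}. Without this weight, the order of the cycle lengths in one dimension was found in unpublished work of Kozma and Sidoravicius (see \cite{GP}). We know of no proof of (\ref{xi}), or of the exponents in it, for any $s$.

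The aim of this paper is to prove these predictions. Let $\Delta$ be the Laplacian on the unit sphere $\mathbb S^2$, and let $\sigma(t)$ be the stationary Brownian motion on $\mathbb S^2$ with generator $\Delta/2$.

\begin{theorem}\label{t:main}
Let $\Lambda=\mathbb Z$, or $\Lambda=[1,L]$ with $\beta^{3/5}\le L\le\beta^2$. For every $k$ and all large $\beta$, uniformly in distinct sites $x_1,\dots,x_k\in\Lambda$,
\[
\Big|\la S^{a_1}_{x_1}\cdots S^{a_k}_{x_k}\ra-s^k\,\mathbf E\prod_{i=1}^k\sigma^{a_i}(x_i/\xi)\Big|\le C\beta^{-1/250},
\]
where $\xi=\beta s^2$ and $C$ depends only on $k$ and $s$.
\end{theorem}

\begin{theorem}\label{t:eos}
Let $\mu(g)$ be the top eigenvalue of $\frac12\Delta+gn^3$ on $L_2(\mathbb S^2)$, where $n^3$ is the third coordinate. For every $g\in\mathbb R$,
\[
\lim_{\beta\to\infty}m\Big(\beta,\frac g{s^3\beta^2}\Big)=s\,\mu'(g).
\]
\end{theorem}

\begin{corollary}\label{c:main}
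(a) On $\mathbb Z$ we have $\la\bS_0\cdot\bS_x\ra=s^2e^{-|x|/\xi}+o(1)$ uniformly in $x\ne0$, and
\[
\frac{\chi(\beta)}{\beta^2}\to\frac23s^4,\qquad
\frac{\sum_xx^2\la\bS_0\cdot\bS_x\ra}{2\xi^2\sum_x\la\bS_0\cdot\bS_x\ra}\to1 .
\]
(b) Let $\Lambda=[1,L]$, $L\ge\beta^{3/5}$, $\beta\to\infty$ and $L/\xi\to\tau$. Then for real $\lambda$
\[
\big\la e^{i\lambda M_\Lambda/sL}\big\ra\to
\begin{cases}
\sin\lambda/\lambda,&\tau=0,\\
\big(e^{\tau\Delta/2+i\lambda n^3}1,1\big),&0<\tau<\infty,\\
1,&\tau=\infty,
\end{cases}
\]
where the scalar product is taken for the uniform probability measure on $\mathbb S^2$.
\end{corollary}

\begin{remark}
The correlation length is identified here through the scaling limit and the second moment. For the decay rate as $|x|\to\infty$ at fixed $\beta$ we have only the bound of Proposition \ref{p:dec}. The exponent $1/250$ is not meant to be sharp.
\end{remark}

The plan of the proof comes from the work of M.~Shcherbina and T.~Shcherbina \cite{SS} on characteristic polynomials of band matrices of width $W$. Their transfer operator has a sphere of saddle points. The modes transverse to this sphere decay on the scale $W$, while the spherical harmonics give eigenvalues $1-cj(j+1)/W^2$ and determine the behaviour at distances $W^2$. We find the same structure in the quantum chain, with $\beta$ in the role of $W^2$. Corollary \ref{c:main}(b) is the counterpart of the crossover from the sine kernel to $1$ in \cite{TSh,SS}.

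In contrast to \cite{SS}, we do not control the whole spectrum of a transfer operator. We show directly that a shift by one site acts on functions of the block spin as $1+\Delta/2\xi$, with an error $o(1/\beta)$. The other ingredients we borrow are the positivity of the Hamiltonian in the valence bond basis \cite{NSS,NS}, the gap estimate of \cite{CGS}, coherent states \cite{Li}, and the energy--entropy inequality for Gibbs states (see \cite{BR}). Lemma \ref{l:cur} is a quantum analogue of the replacement lemmas used for hydrodynamic limits.

Section 2 introduces the transfer operator $K$ and reduces the theorems to the relation (\ref{main}) and three propositions. Section 3 contains the a priori estimates. Relation (\ref{main}) is proved in Section 4, and some standard arguments are collected in the Appendix.

\section{Reduction to a transfer operator}

Throughout, $\beta$ is large. The constants $C,c>0$ may depend on $s$, $g$ and the polynomials involved, but not on $\beta$, $\Lambda$ or the positions of sites. Set
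\[
\ell_0=[\beta^{0.49}],\quad\ell=[\beta^{0.51}],\quad\ell_1=[\beta^{0.56}],\quad
\varepsilon=\beta^{-3/2}\log^2\beta,\quad\theta=1/250 .
\]
From now on $\la\cdot\ra$ denotes either the Gibbs state on $\mathbb Z$ (in which case $V=0$ below), or a state
\begin{equation}\label{state}
\rho=\frac{e^{-\beta H_\Lambda+V}}{\Tr e^{-\beta H_\Lambda+V}},\quad\Lambda=[1,L],\quad\beta^{3/5}\le L\le\beta^2,\quad V=V^*,\quad\|V\|\le C\log^2\beta .
\end{equation}
We put $\|X\|_2=\la X^*X\ra^{1/2}$. For operators, $O(\cdot)$ refers to the operator norm.

Consider the operators $\sum_zw_zS_z^a$, where $w$ is real and
\begin{equation}\label{w}
\mathrm{diam\,supp}\,w\le C\ell,\qquad|w_z|\le C/\ell,\qquad|w_{z+1}-w_z|\le C/\ell^2 .
\end{equation}
We call \emph{slow} any polynomial in boundedly many such operators, with bounded degree and coefficients. The commutator of two slow operators is $\ell^{-1}$ times a slow operator.

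Fix weights $\kappa_z\ge0$ which vanish outside $[1,\ell]$, sum to $1$ and satisfy (\ref{w}). Define
\begin{equation}\label{n}
B_y=(y,y+2\ell],\qquad\hn_y=s^{-1}\sum_z\kappa_{z-y}\bS_z .
\end{equation}
Only those $y$ with $B_y\subset\Lambda$ are used. For a real polynomial $q$ on $\mathbb R^3$, the operator $q(\hn_y)$ is defined by symmetrizing each monomial. Thus
\begin{equation}\label{prod}
q_1(\hn_y)q_2(\hn_y)=(q_1q_2)(\hn_y)+O(\ell^{-1}).
\end{equation}

Let $\mathcal R=n\times\nabla$, and extend the spherical Laplacian to $\mathbb R^3$ by $\Delta=\mathcal R\cdot\mathcal R$. Let $\mathcal Y_j$ consist of the polynomials
\[
Y(n)=Y_0(n)\big(1+\tfrac j2(1-|n|^2)\big),
\]
where $Y_0$ is real, harmonic and homogeneous of degree $j$. Put $\mathcal Y=\bigoplus_j\mathcal Y_j$. Every real polynomial agrees on $\mathbb S^2$ with an element of $\mathcal Y$. The correction factor is chosen so that
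\begin{equation}\label{rad}
n\cdot\nabla Y\ \text{ is divisible by }\ 1-|n|^2\qquad(Y\in\mathcal Y).
\end{equation}
The transfer operator is
\[
K=1+\frac\Delta{2\xi},\qquad K|_{\mathcal Y_j}=\lambda_j=1-\frac{j(j+1)}{2\xi}.
\]

Let $Y\in\mathcal Y$, and let $I$ be an interval of at most $\ell_1$ values of $y$. Let $F$ be a slow operator commuting with $V$, and suppose that $F$ and $V$ act only on sites $\le\min I$. The central estimate of the paper is
\begin{equation}\label{main}
\sum_{y\in I}\Big|\la F\,Y(\hn_{y+1})\ra-\la F\,(KY)(\hn_y)\ra\Big|\le C\ell_1\beta^{-1-\theta}.
\end{equation}
We also need the following three statements.

\begin{proposition}\label{p:glue}
For all $L\ge1$ and $b\ge0$,
\[
0\le\log Z_L(b)-Lp(b)\le\log(2sL+1).
\]
\end{proposition}

\begin{proposition}\label{p:reg}
Let $q$ be a real polynomial, and let $\eta=C\beta^{-1/6}$.

(i) If $|y-y'|\le\ell_1$, then $\|q(\hn_y)-q(\hn_{y'})\|_2\le\eta$. If $(y,y+\ell_1]\subset\Lambda$, then $\|\hn^3_y-(s\ell_1)^{-1}M_{(y,y+\ell_1]}\|_2\le\eta$.

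(ii) If $q=0$ on $\mathbb S^2$, then $\|q(\hn_y)\|_2\le\eta$. If $q\ge0$ on $\mathbb S^2$, then $\la q(\hn_y)\ra\ge-\eta$.

(iii) If $x_1,\dots,x_k$ are distinct and $|x_i-y_i|\le2\ell$, then
\[
|\la S^{a_1}_{x_1}\cdots S^{a_k}_{x_k}\ra-s^k\la\hn^{a_1}_{y_1}\cdots\hn^{a_k}_{y_k}\ra|\le\eta .
\]

(iv) In the state (\ref{state}), if $X$ is slow and commutes with $V$, and $V'$ is Hermitian with $\|V'\|\le1$, then
\[
\Big|\frac{\Tr Xe^{-\beta H_\Lambda+V+V'}}{\Tr e^{-\beta H_\Lambda+V}}-\la X\ra-\la XV'\ra\Big|\le\eta\|V'\|+C\|V'\|^2 .
\]
\end{proposition}

\begin{proposition}[\cite{MS,KT}]\label{p:dec}
For $V=0$ and every $\Lambda$, $\ |\la\bS_x\cdot\bS_u\ra|\le Ce^{-c|x-u|/\beta}$.
\end{proposition}

We now derive the main results from these statements.

\medskip
\textit{Proof of Theorem \ref{t:main}.}
Here $V=0$. We show by induction on $k$ that, for real polynomials $q_i$ and $y_1\le\dots\le y_k$,
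\begin{equation}\label{multi}
\la q_1(\hn_{y_1})\cdots q_k(\hn_{y_k})\ra=\mathbf E\prod_iq_i(\sigma(y_i/\xi))+O(\beta^{-\theta}).
\end{equation}
By Proposition \ref{p:reg}(ii) and linearity we may take $q_k=Y\in\mathcal Y_j$. If $j=0$, this factor is constant. If $j\ge1$ and $k=1$, both expectations vanish by rotation invariance.

In the remaining case let $F$ be the product of the first $k-1$ factors, and put $u(y)=\la FY(\hn_y)\ra$. For $y\ge y_{k-1}+\ell$ write $u(y+1)=\lambda_ju(y)+r_y$. Split the range of $y$ into intervals of length $\ell_1$, starting from the right, and apply (\ref{main}) on each of them. This gives
\[
\sum_y\lambda_j^{y_k-1-y}|r_y|\le C\ell_1\beta^{-1-\theta}\sum_{i\ge0}\lambda_j^{i\ell_1}\le C\beta^{-\theta}.
\]
The range $y_{k-1}\le y\le y_{k-1}+\ell$ is covered by Proposition \ref{p:reg}(i). Hence
\[
u(y_k)=e^{-j(j+1)(y_k-y_{k-1})/2\xi}\,u(y_{k-1})+O(\beta^{-\theta}).
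\]
The expectation on the right of (\ref{multi}) obeys the same relation with no error. By (\ref{prod}), $u(y_{k-1})$ is an expression with $k-1$ factors up to $O(\ell^{-1})$, so (\ref{multi}) follows.

Finally, order the $x_i$ and take $y_i=x_i$, or $y_i=\min\{x_i,L-2\ell\}$ for a finite chain. Apply Proposition \ref{p:reg}(iii). Replacing $y_i$ by $x_i$ changes the Brownian expectation by $O(\sqrt{\ell/\xi})$. $\square$

\medskip
\textit{Proof of Corollary \ref{c:main}.}
We have $\mathbf E\,\sigma(0)\cdot\sigma(t)=e^{-|t|}$ and $\la S_0^3S_x^3\ra=\frac13\la\bS_0\cdot\bS_x\ra$. So (a) follows from Theorem \ref{t:main}, Proposition \ref{p:dec} and dominated convergence.

For $\tau<\infty$, Theorem \ref{t:main} shows that the moments of the bounded observable $M_\Lambda/sL$ converge to those of $\int_0^1\sigma^3(\tau t)\,dt$. The Feynman--Kac formula then gives (b). For $\tau=\infty$ the second moment tends to zero by Proposition \ref{p:dec}. $\square$

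\medskip
\textit{Proof of Theorem \ref{t:eos}.}
By symmetry let $g\ge0$. Put $b=g/(\beta s\xi)$, $L=[\xi\log^2\beta]$ and $t=\ell_1/\xi$, and fix $\epsilon>0$. The top eigenfunction of $\frac12\Delta+gn^3$ is smooth and strictly positive. Truncating its harmonic expansion, we obtain $\psi\in\mathcal Y$ such that
\begin{equation}\label{psi}
\psi>0,\qquad\big|\big(\tfrac12\Delta+gn^3-\mu(g)\big)\psi\big|\le\epsilon\psi\qquad\text{on }\mathbb S^2 .
\end{equation}

We switch on the field in steps. For $y_k=k\ell_1\le L-2\ell$ put
\[
V_k=\beta b\,M_{[1,y_k]},\qquad U_k=\Tr\psi(\hn_{y_k})e^{-\beta H_\Lambda+V_k},
\]
and let $\la\cdot\ra_k$ be the state (\ref{state}) with $V=V_k$. Note that $\|V_k\|\le g\log^2\beta$ and $\|V_{k+1}-V_k\|\le gt$. Apply Proposition \ref{p:reg}(iv), and then (\ref{main}) with $F=1$ together with Proposition \ref{p:reg}(i). Uniformly in $k$,
\begin{align*}
\frac{U_{k+1}}{\Tr e^{-\beta H_\Lambda+V_k}}
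&=\la\psi(\hn_{y_{k+1}})\ra_k+\la\psi(\hn_{y_{k+1}})(V_{k+1}-V_k)\ra_k+o(t)\\
&=\la\psi(\hn_{y_k})\ra_k+t\,\big\la(\tfrac12\Delta\psi+gn^3\psi)(\hn_{y_k})\big\ra_k+o(t).
\end{align*}
By (\ref{psi}) and Proposition \ref{p:reg}(ii), we have $c\le\la\psi(\hn_{y_k})\ra_k\le C$ and
\[
|\log(U_{k+1}/U_k)-t\mu(g)|\le t(\epsilon+o(1)).
\]
The field on the sites beyond the last $y_k$ changes the logarithm of the partition function by $O(t)$. Summing over $k$, we get
\[
\Big|\log\frac{Z_L(b)}{Z_L(0)}-\frac L\xi\mu(g)\Big|\le\frac L\xi(\epsilon+o(1))+O(1).
\]
Since $L/\xi\gg\log L$, Proposition \ref{p:glue} yields $\xi(p(b)-p(0))\to\mu(g)$. The left side is convex in $g$, and its derivative in $g$ is $m/s$. As $\mu$ is differentiable, the derivatives converge as well. $\square$

\section{Preliminary results}

\subsection{Analysis of the partition function}

\textit{Proof of Proposition \ref{p:glue}.}
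Let $\widetilde Z_L$ be the trace of $e^{-\beta(H_\Lambda-bM_\Lambda)}$ over the highest weight vectors of the total spin. Since $b\ge0$, we have $\widetilde Z_L\le Z_L\le(2sL+1)\widetilde Z_L$. Since $h_x\ge0$, we have $Z_{L_1+L_2}\le Z_{L_1}Z_{L_2}$. By Fekete's lemma it is therefore enough to prove
\begin{equation}\label{super}
\widetilde Z_{L_1+L_2}\ge\widetilde Z_{L_1}\widetilde Z_{L_2}.
\end{equation}

Realize the spin at $x$ on polynomials of degree at most $2s$ in a variable $t_x$, with $S^+=\partial$, $S^3=s-t\partial$ and $S^-=2st-t^2\partial$. Put
\[
[ij]=t_j-t_i,\qquad[i\infty]=-[\infty i]=1,\qquad[\infty\infty]=0 .
\]
A \emph{diagram} is a loopless multigraph on the ordered set $\{1,\dots,L,\infty\}$ in which every finite vertex has degree $2s$. We identify it with the product of $[ij]$, $i<j$, over its edges. The edges $ik$ and $jl$ \emph{cross} if $i<j<k<l$.

By a classical theorem of invariant theory (see \cite{KR,NS}), the non-crossing diagrams form a basis of the highest weight space. Every diagram is reduced to this basis by repeated use of
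\begin{equation}\label{pl}
[ik][jl]=[ij][kl]+[il][jk],\qquad i<j<k<l .
\end{equation}
The operator $M_\Lambda$ is diagonal in this basis.

View each spin as the symmetric part of $2s$ spins $\frac12$, one for each half-edge. Then $2h_x$ is the sum of $1-T$ over all pairs consisting of a half-edge at $x$ and a half-edge at $x'=x+1$, where $T$ exchanges the two. Apply one such term to a non-crossing diagram.

If one of the two half-edges belongs to an edge $xx'$, the result is a multiple of the same diagram. Otherwise the edges are $xi$ and $x'j$ with $i,j\notin\{x,x'\}$, and
\[
(1-T)[xi][x'j]=[xx'][ij].
\]
This is zero if $i=j$. If $i\ne j$, the absence of crossings leaves three orders:
\[
x'<j<i,\qquad j<i<x,\qquad i<x<x'<j .
\]
In each of them, writing all brackets in increasing order gives \emph{minus} a diagram which contains the edge $xx'$. Reduction by (\ref{pl}) has non-negative coefficients. It also keeps the edge $xx'$, because this edge crosses nothing.

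It follows that the matrix of $-\beta(H_\Lambda-bM_\Lambda)$ has non-negative off-diagonal entries. Passing to a principal submatrix can only decrease the trace of its exponential, as one sees by adding a multiple of the identity and expanding.

Take the submatrix indexed by the diagrams with no edge between $[1,L_1]$ and $(L_1,L_1+L_2]$. These are exactly the products of basis diagrams of the two pieces. The operator $h_{L_1}$ does not contribute to this submatrix, since it produces only diagrams with the edge $\{L_1,L_1+1\}$. So the submatrix is the tensor sum of the matrices of the two pieces, and (\ref{super}) follows. $\square$

\medskip
For an interval $B$ put $\mathbf J_B=\sum_{x\in B}\bS_x$ and
\begin{equation}\label{N}
N_B=\sum_{x,u\in B,\ x\ne u}h_{xu}=s|B|(s|B|+1)-\mathbf J_B^2,\qquad\delta_y=\ell^{-2}N_{B_y}.
\end{equation}
The operator $N_B$ commutes with every rotation invariant operator supported in $B$, and $0\le\delta_y\le C$. The next lemma is essentially contained in \cite{CGS}. Its proof is recalled in the Appendix.

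\begin{lemma}\label{l:path}
For distinct sites $x_0,\dots,x_k$,
\begin{equation}\label{path}
h_{x_0x_k}\le4k\sum_{i=1}^kh_{x_{i-1}x_i}.
\end{equation}
Moreover, $N_B\le4|B|^3H_B$, and
\begin{equation}\label{EB}
E_B:=\frac4\beta\log\Tr e^{-\beta H_B/2}\le C(\sqrt\beta+|B|)\,\varepsilon .
\end{equation}
\end{lemma}

\begin{lemma}\label{l:en}
For every interval $B\subset\Lambda$ with $\sqrt\beta\le|B|\le\beta$, and every interval $I$ with $|I|\le\ell_1$,
\begin{gather}
\la H_B\ra\le C|B|\,\varepsilon,\label{en1}\\
\sum_{y\in I}\la\delta_y^2\ra\le C\ell_1\beta^{-0.54}\log^2\beta .\label{en2}
\end{gather}
\end{lemma}

\textit{Proof.}
Let $\rho_B$ be the restriction of the state to $B$, and write $Z_B=\Tr e^{-\beta H_B}$. The relative entropy of $\rho_B$ with respect to $e^{-\beta H_B}/Z_B$ is
\[
\mathcal D_B=\log Z_B+\beta\la H_B\ra-\Ent(\rho_B).
\]
We claim that $\mathcal D_B\le C\log^2\beta$.

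For the state (\ref{state}), let $\Lambda',\Lambda''$ be the two components of $\Lambda\setminus B$. Subadditivity of the entropy, the bound $h_x\ge0$ and the Gibbs variational principle give
\[
\log Z_\Lambda-2\|V\|\le\Ent(\rho)-\beta\la H_\Lambda\ra\le\log(Z_{\Lambda'}Z_BZ_{\Lambda''})-\mathcal D_B .
\]
By Proposition \ref{p:glue}, $\mathcal D_B\le3\log(2sL+1)+2\|V\|$.

On $\mathbb Z$, the pressure equals the mean entropy minus $\beta\la h_0\ra$ (see \cite{BR}). Hence $|B|p(0)\le\Ent(\rho_B)-\beta\la H_B\ra$, and Proposition \ref{p:glue} gives $\mathcal D_B\le\log(2s|B|+1)$. This proves the claim.

Let $\Pi$ be the spectral projection of $H_B$ on $(E_B,\infty)$. The entropy inequality, applied to $\beta H_B\Pi/4$, gives
\begin{equation}\label{tail}
\frac\beta4\la H_B\Pi\ra\le\mathcal D_B+\log\Big(1+e^{-\beta E_B/4}\,\frac{\Tr e^{-\beta H_B/2}}{Z_B}\Big)\le C\log^2\beta .
\end{equation}
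Together with (\ref{EB}) this proves (\ref{en1}).

To prove (\ref{en2}), choose $B\subset\Lambda$ of length $2\ell_1$ which contains all $B_y$, $y\in I$. Put $\mathcal Q=\sum_{y\in I}\delta_y^2$. The operators $N_{B_y}$ and $N_B$ commute, and $N_{B_y}\le N_B$. Also $\delta_y^2\le C\delta_y\le C\ell H_{B_y}$. Therefore
\[
\mathcal Q\le\ell_1\ell^{-4}N_B^2,\qquad\mathcal Q\le C\ell^2H_B .
\]
Since $\mathcal Q\ge0$, we have $\mathcal Q\le2(1-\Pi)\mathcal Q(1-\Pi)+2\Pi\mathcal Q\Pi$. In the first term use the first bound, recalling that $N_B$ commutes with $H_B$ and $N_B\le C\ell_1^3H_B$. In the second term use the second bound and (\ref{tail}). We obtain
\[
\ell_1^{-1}\la\mathcal Q\ra\le C\ell^{-4}(\ell_1^4\varepsilon)^2+\frac{C\ell^2\log^2\beta}{\ell_1\beta}
\le C\beta^{-0.56}\log^4\beta+C\beta^{-0.54}\log^2\beta .\qquad\square
\]

\subsection{Analysis of slow operators}

\textbf{Block spins.} By (\ref{path}) and (\ref{en1}),
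\begin{equation}\label{hxu}
\la h_{xu}\ra\le Ck^2\varepsilon\qquad\text{if }|x-u|\le k,\quad\ell\le k\le3\ell_1 .
\end{equation}
For real $w$ we have the identity
\begin{equation}\label{sq}
\Big(\sum_zw_z\bS_z\Big)^2=s^2\Big(\sum_zw_z\Big)^2+s\sum_zw_z^2-\sum_{x\ne u}w_xw_uh_{xu}.
\end{equation}
Suppose that $\sum w_z=0$, $\sum|w_z|\le C$, $|w_z|\le C/\ell$, and that $w$ is supported in an interval of length $k$ as in (\ref{hxu}). Since $\ell^{-1}\le\ell^2\varepsilon$, it follows that
\begin{equation}\label{var}
\Big\|\sum_zw_zS_z^a\Big\|_2\le Ck\sqrt\varepsilon .
\end{equation}
By (\ref{sq}) again, $1-\hn_y^2$ differs by $O(\ell^{-1})$ from a rotation invariant operator lying between $0$ and $C\delta_y$. That operator commutes with $\delta_y$, so
\begin{equation}\label{len}
(1-\hn_y^2)^2\le C(\delta_y^2+\ell^{-2}),\qquad\|1-\hn_y^2\|_2\le C\ell\sqrt\varepsilon .
\end{equation}

\textbf{Odd operators.} Let $Q_{xu}$ be the projection on the range of $h_{xu}$. The non-zero eigenvalues of $h_{xu}$ are at least $2s$, so $Q_{xu}\le h_{xu}$. The kernel of $h_{xu}$ is the multiplet of spin $2s$, which is symmetric under the exchange of $x$ and $u$.

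Call an operator $E$ on these two sites \emph{odd} if it changes sign under the exchange. Examples are the components of $\bS_u-\bS_x$ and $\bS_x\times\bS_u$. With $Q=Q_{xu}$, an odd operator satisfies $(1-Q)E(1-Q)=0$, that is,
\begin{equation}\label{odd0}
E=QE+EQ-QEQ .
\end{equation}
Move $Q$ to the outside and use the Cauchy--Schwarz inequality. For $\|E\|\le C$ and any $X,X'$ this gives
\begin{equation}\label{odd}
|\la XEX'\ra|\le C\Big(\|X\|\|X'\|\la h_{xu}\ra^{1/2}+\|[X,Q]\|\,\|X'\|+\|X\|\,\|[X',Q]\|\Big).
\end{equation}
Since $\bS_z+\bS_{z+1}$ commutes with $Q_{z,z+1}$, condition (\ref{w}) implies
\begin{equation}\label{comQ}
\|[X,Q_{z,z+1}]\|\le C\ell^{-2}\qquad\text{for slow }X .
\end{equation}

\textbf{Coherent states.} The spin coherent states $|\Omega\ra$, $\Omega\in\mathbb S^2$, satisfy (see \cite{Li})
\[
\int|\Omega\ra\la\Omega|\,d\Omega=1,\qquad(s+1)\int\Omega\,|\Omega\ra\la\Omega|\,d\Omega=\bS
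\]
for the suitably normalized uniform measure. Fix $y$ and $z$, and use product coherent states on the sites $u\in(y,y+\ell]\setminus\{z,z+1\}$. Put
\[
n(\Omega)=\frac{s+1}s\sum_u\kappa_{u-y}\Omega_u,\qquad
\Op(\varphi)=\int|\Omega\ra\la\Omega|\otimes\varphi(n(\Omega))\,d\Omega ,
\]
where $\varphi$ takes values in the operators on the sites $z,z+1$. Note that $|n(\Omega)|\le3$.

The map $\Op$ is unital and positive, so $\Op(\varphi)^2\le\Op(\varphi^2)$ for Hermitian $\varphi$. For a scalar polynomial $q$,
\begin{equation}\label{op}
\Op(q)=q(\hn_y)+O(\ell^{-1}).
\end{equation}
Indeed, expand both sides over tuples of sites. The terms with distinct sites outside $\{z,z+1\}$ coincide, and the other terms have total weight $O(\ell^{-1})$.

\textbf{Gibbs inequalities.} The following lemma is proved in the Appendix.

\begin{lemma}\label{l:kms}
Let $\la\cdot\ra$ be the state proportional to $e^{-\mathcal H}$ on a finite-dimensional space, and put $\mathcal C(X)=\la[X^*,[\mathcal H,X]]\ra$. Then
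\begin{equation}\label{kms}
|\la X[\mathcal H,A]\ra-\la[X,A]\ra|^2\le\mathcal C(X)\,\mathcal C(A).
\end{equation}
For Hermitian $V'$ with $\|V'\|\le1$,
\begin{equation}\label{duh}
\Big|\frac{\Tr Xe^{-\mathcal H+V'}}{\Tr e^{-\mathcal H}}-\la X\ra-\la XV'\ra\Big|\le\sqrt{2\mathcal C(X)}\,\|V'\|+\|X\|\|V'\|^2 .
\end{equation}
\end{lemma}

We use it with $\mathcal H=\beta H_\Lambda-V$. In our application of (\ref{kms}) all terms are expectations of fixed local operators, so the inequality passes to the state on $\mathbb Z$.

\begin{lemma}\label{l:C}
If $X$ is slow and commutes with $V$, then $\mathcal C(X)\le C\beta\ell^{-3}$.
\end{lemma}

\textit{Proof.}
Write $\mathbf j_z=\bS_z\times\bS_{z+1}$. The commutation relations give
\begin{equation}\label{cur}
\Big[h_z,\sum_uw_uS_u^a\Big]=i(w_{z+1}-w_z)j_z^a .
\end{equation}
So $[h_z,X]$ is a bounded sum of terms $\ell^{-2}X_1j_z^aX_2$ with slow $X_1,X_2$. It vanishes unless $z$ lies in a bounded number of intervals of length $O(\ell)$.

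Since $\mathbf j_z$ is a vector operator, for $w$ as in (\ref{w}) we have
\[
\Big[\sum_uw_uS_u^{a'},j^a_z\Big]=iw_z\sum_c\epsilon_{a'ac}\,j_z^c+O(\ell^{-2}).
\]
Therefore $[X^*,[h_z,X]]$ is a bounded sum of terms $\ell^{-3}X_1j_z^aX_2$, plus $O(\ell^{-4})$. By (\ref{odd}) and (\ref{comQ}), its expectation is $O(\ell^{-3}\la h_z\ra^{1/2}+\ell^{-4})$. Sum over $z$, using (\ref{en1}) and $\sqrt\varepsilon\le\ell^{-1}$. $\square$

\medskip
\textit{Proof of Proposition \ref{p:reg}.}
Note that $\ell_1\sqrt\varepsilon\le\beta^{-1/6}$.

(i) Up to $O(\ell^{-1})$, the difference $q(\hn_y)-q(\hn_{y'})$ equals $\sum_aX_a(\hn_y^a-\hn_{y'}^a)$ with bounded $X_a$. Both claims now follow from (\ref{var}).

(ii) A polynomial which vanishes on $\mathbb S^2$ is divisible by $1-|n|^2$, so the first claim follows from (\ref{prod}) and (\ref{len}). If $q\ge0$ on $\mathbb S^2$, then for $|n|\le3$ and any $r>0$,
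\[
q(n)\ge-C\big(r+r^{-1}(1-|n|^2)^2\big).
\]
Apply $\Op$, use (\ref{op}) and (\ref{len}), and take $r=\ell\sqrt\varepsilon$.

(iii) Expand the product of the $\hn_{y_i}^{a_i}$ over sites $u_1,\dots,u_k$. The tuples in which the $u_i$ meet each other or the $x_i$ have total weight $O(\ell^{-1})$. In the other tuples replace $u_i$ by $x_i$, one at a time. By (\ref{odd}) and (\ref{hxu}), each replacement costs $O(\ell\sqrt\varepsilon)$.

(iv) Combine (\ref{duh}) with Lemma \ref{l:C}. $\square$

\section{Analysis of $K$}

\begin{theorem}\label{t:K}
The estimate (\ref{main}) holds.
\end{theorem}

\subsection{Proof of Theorem \ref{t:K}}

Fix $y\in I$, and write $\hn=\hn_y$ and $G=\mathcal RY=n\times\nabla Y$. Introduce the averaged gradient and the averaged spin current
\[
\mathbf d=\hn_{y+1}-\hn_y=s^{-1}\sum_z\kappa_{z-y}(\bS_{z+1}-\bS_z),\qquad
\mathbf j=s^{-2}\sum_z\kappa_{z-y}\,\bS_z\times\bS_{z+1},
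\]
and set
\[
\omega_y=\big(\ell\ell_0^{-1}\la\delta_y^2\ra+\ell^{-1}\big)^{1/2}.
\]
The proof has three steps. We remove the radial mode, replace the gradient by the current, and compute the current from the rotation symmetry.

\begin{lemma}\label{l:rad}
We have
\[
\la F(Y(\hn_{y+1})-Y(\hn))\ra=\la F\,(G\times n)(\hn)\cdot\mathbf d\ra+O(\sqrt\varepsilon\,\omega_y+\ell^{-2}).
\]
\end{lemma}

\begin{lemma}\label{l:cur}
We have
\[
\la F\,(G\times n)(\hn)\cdot\mathbf d\ra=\la F\,G(\hn)\cdot\mathbf j\ra+O(\sqrt\varepsilon\,\omega_y+\ell^{-2}).
\]
\end{lemma}

\begin{lemma}\label{l:ward}
We have
\[
\la F\,G(\hn)\cdot\mathbf j\ra=\frac1{2\xi}\la F\,(\Delta Y)(\hn)\ra+O(\ell^{-2}).
\]
\end{lemma}

Assume the lemmas for the moment. By (\ref{en2}) and the Cauchy--Schwarz inequality,
\[
\sum_{y\in I}\omega_y\le C\ell_1\big(\beta^{-0.52}\log^2\beta+\beta^{-0.51}\big)^{1/2}\le C\ell_1\beta^{-0.255}.
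\]
So the left side of (\ref{main}) is at most
\[
C\ell_1\big(\beta^{-1.005}\log\beta+\beta^{-1.02}\big)\le C\ell_1\beta^{-1-\theta}.\qquad\square
\]

\subsection{Proofs of Lemmas \ref{l:rad}--\ref{l:ward}}

Recall that $F$ is bounded and commutes with all operators supported to the right of $y$.

\medskip
\textit{Proof of Lemma \ref{l:rad}.}
By (\ref{w}) we have $d^a=O(\ell^{-1})$ and $[d^a,\hn^c]=O(\ell^{-2})$. Hence
\[
Y(\hn_{y+1})-Y(\hn)=(\nabla Y)(\hn)\cdot\mathbf d+O(\ell^{-2}).
\]
Since $G\times n=|n|^2\nabla Y-n\,(n\cdot\nabla Y)$, property (\ref{rad}) gives
\[
\nabla Y=G\times n+(1-|n|^2)R(n)
\]
with a vector polynomial $R$. By (\ref{prod}), the contribution of the last term is at most
\[
C\|1-\hn^2\|_2\max_a\|d^a\|_2+C\ell^{-2}.
\]
Now (\ref{var}), applied to $\ell d^a$, gives $\|d^a\|_2\le C\sqrt\varepsilon$. By (\ref{len}), $\|1-\hn^2\|_2\le C\omega_y$. $\square$

\medskip
\textit{Proof of Lemma \ref{l:cur}.}
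For $n\in\mathbb R^3$ define a Hermitian odd operator on the sites $z,z+1$ by
\[
\mathcal E_z(n)=s^{-1}(G(n)\times n)\cdot(\bS_{z+1}-\bS_z)-s^{-2}G(n)\cdot(\bS_z\times\bS_{z+1}).
\]
We have to estimate $\sum_z\kappa_{z-y}\la F\mathcal E_z(\hn)\ra$, where the polynomials in $\hn$ stand to the left of the two-site operators.

For each of these polynomials $q$, the operator $q(\hn)-\Op(q)$ is $O(\ell^{-1})$ by (\ref{op}). Its commutator with $Q_{z,z+1}$ is $O(\ell^{-2})$ by (\ref{comQ}). So (\ref{odd}) lets us replace $\mathcal E_z(\hn)$ by $\Op(\mathcal E_z)$, with an error $O(\ell^{-1}\la h_z\ra^{1/2}+\ell^{-2})$. Applying (\ref{odd0}) to $\Op(\mathcal E_z)$, we get
\begin{equation}\label{E1}
|\la F\mathcal E_z(\hn)\ra|\le C\la h_z\ra^{1/2}\big(\la\Op(\mathcal E_z^2)\ra+\la h_z\ra+\ell^{-2}\big)^{1/2}+C\ell^{-2}.
\end{equation}

\emph{Step 1: $\mathcal E_z$ vanishes on symmetric states with at most one spin wave.}
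Put $\nu=s-n\cdot\bS_z$ and $\nu'=s-n\cdot\bS_{z+1}$. We claim that for $|n|\le3$
\begin{equation}\label{E2}
\mathcal E_z(n)^2\le C\big((\nu\nu')^2+h_z+(1-|n|^2)^2\big).
\end{equation}
Both $\mathcal E_z$ and $\nu\nu'$ are Lipschitz in $n$, so it suffices to consider $|n|=1$. Rotate $n$ to $e_3$. Since $G\perp n$,
\[
s^2\mathcal E_z=(G\times e_3)\cdot(\nu\,\bS_{z+1}-\nu'\,\bS_z).
\]
This is a combination, with bounded coefficients, of the two fixed operators
\[
E^\pm=S^\pm_{z+1}\nu-S^\pm_z\nu' .
\]
The kernel of $h_z$ is spanned by the vectors $(S_z^-+S_{z+1}^-)^k|s,s\ra$, $0\le k\le4s$. The operator $\nu\nu'$ preserves the total $S^3$, and it annihilates such a vector only if $k\le1$. So the kernel of $(\nu\nu')^2+h_z$ is spanned by the vectors with $k=0$ and $k=1$.

The operators $E^\pm$ clearly annihilate the first of these. They send the second to
\[
(S_{z+1}^\pm S_z^--S_z^\pm S_{z+1}^-)|s,s\ra=0 .
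\]
As the space is finite-dimensional, $(E^\pm)^*E^\pm\le C((\nu\nu')^2+h_z)$. This proves (\ref{E2}).

\emph{Step 2: two spin waves rarely sit on the same bond.}
Let
\[
\Xi_z=s^{-2}\sum_{u,v}\kappa_{u-y}\kappa_{v-y}\,h_{uz}h_{v,z+1},
\]
where $u,v,z,z+1$ are distinct. Each term is a product of commuting non-negative operators, so $0\le\Xi_z\le C$. Expanding over sites as in (\ref{op}), we find
\[
\Op((\nu\nu')^2)=\Xi_z^2+O(\ell^{-1})\le C\Xi_z+C\ell^{-1}.
\]
Thus (\ref{E2}), (\ref{op}) and (\ref{len}) give
\begin{equation}\label{E3}
\Op(\mathcal E_z^2)\le C\big(\Xi_z+h_z+\delta_y^2+\ell^{-1}\big).
\end{equation}

Take any $z'\in(z+1,z+1+\ell_0]$ different from $u$ and $v$. It lies in $B_y$. By (\ref{path}) we have $h_{v,z+1}\le8(h_{vz'}+h_{z',z+1})$, and all three operators commute with $h_{uz}$. Hence
\[
h_{uz}h_{v,z+1}\le8h_{uz}h_{vz'}+Ch_{z',z+1}.
\]
Average over $z'$, and then over $z$ with the weights $\kappa_{z-y}$. By (\ref{path}) and (\ref{en1}), the last term contributes at most $C\ell_0^2\varepsilon\le C\ell^{-1}$. Therefore
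\[
\sum_z\kappa_{z-y}\la\Xi_z\ra\le\frac C{\ell^3\ell_0}\sum\la h_{uz}h_{vz'}\ra+\frac C\ell,
\]
where the sum on the right runs over all distinct $u,z,v,z'\in B_y$.

This sum of operators differs from $N_{B_y}^2$ only by products $hh'$ belonging to overlapping pairs of sites. For those we have $hh'+h'h\ge-C(h+h')$. So the sum is at most
\[
N_{B_y}^2+C\ell N_{B_y}\le C\ell^4(\delta_y^2+\ell^{-2}).
\]
We conclude that $\sum_z\kappa_{z-y}\la\Xi_z\ra\le C\omega_y^2$.

Finally, $\sum_z\kappa_{z-y}\la h_z\ra\le C\varepsilon\le C\omega_y^2$ by (\ref{en1}). Insert (\ref{E3}) into (\ref{E1}), sum over $z$ with the weights $\kappa_{z-y}$, and use the Cauchy--Schwarz inequality. This proves the lemma. $\square$

\medskip
\textit{Proof of Lemma \ref{l:ward}.}
We rotate the part of the chain which lies to the right of $y$. Put
\[
\phi_z=\sum_{u<z}\kappa_{u-y},\qquad A^a=\sum_z\phi_zS^a_z .
\]
The operator $A^a$ commutes with $F$ and $V$. By (\ref{cur}),
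\[
[\mathcal H,A^a]=i\xi j^a .
\]
Since $S_z^a+S_{z+1}^a$ commutes with $j_z^a$, we also have
\[
\mathcal C(A^a)\le C\beta\sum_z\kappa_z^2\le C\beta/\ell .
\]
Apply (\ref{kms}) with $X=FG^a(\hn)$, use Lemma \ref{l:C}, and sum over $a$:
\begin{equation}\label{W1}
i\xi\la F\,G(\hn)\cdot\mathbf j\ra=\sum_a\la F[G^a(\hn),A^a]\ra+O(\beta\ell^{-2}).
\end{equation}

Next, $[\hn^{a'},A^a]=i\sum_c\epsilon_{a'ac}\tilde n^c$, where $\tilde n=s^{-1}\sum_z\kappa_{z-y}\phi_z\bS_z$ is slow. We have
\[
\sum_z\kappa_{z-y}\phi_z=\tfrac12\Big(1-\sum_z\kappa_z^2\Big)=\tfrac12+O(\ell^{-1}),
\]
so (\ref{var}) gives $\|\tilde n^c-\hn^c/2\|_2\le C\ell\sqrt\varepsilon$. Since $\mathcal R^a=\sum_{a',c}\epsilon_{a'ac}\,n^c\partial_{a'}$, the Leibniz rule and (\ref{prod}) yield
\[
\sum_a\la F[G^a(\hn),A^a]\ra=\frac i2\sum_a\la F(\mathcal R^aG^a)(\hn)\ra+O(\ell\sqrt\varepsilon)
=\frac i2\la F(\Delta Y)(\hn)\ra+O(\ell\sqrt\varepsilon).
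\]
Insert this into (\ref{W1}) and divide by $i\xi$. As $\ell\sqrt\varepsilon\le\beta\ell^{-2}$, the lemma follows. $\square$

\section{Appendix}

\textit{Proof of Lemma \ref{l:path}.}
Embed each spin as the symmetric subspace of $2s$ spins $\frac12$. Let $T_{xu}$ exchange the first of them at $x$ with the first at $u$. For $\varphi$ in the product of the symmetric subspaces,
\[
(\varphi,h_{xu}\varphi)=s^2\|\varphi-T_{x u}\varphi\|^2 .
\]
The transposition $T_{x_0x_k}$ is a product of the $T_{x_{i-1}x_i}$, each used at most twice. Hence
\[
\|\varphi-T_{x_0x_k}\varphi\|\le2\sum_i\|\varphi-T_{x_{i-1}x_i}\varphi\| .
\]
This gives (\ref{path}), and summing over pairs gives $N_B\le4|B|^3H_B$.

Let $|B|=k$. On the multiplets of spin $sk-r$, formula (\ref{N}) gives $N_B=r(2sk+1-r)\ge skr$, so $H_B\ge sr/4k^2$ there. There are at most $k^r$ such multiplets. If $k\le c\sqrt{\beta/\log\beta}$ with a small $c$, then
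\[
\Tr e^{-\beta H_B/2}\le(2sk+1)\sum_{r\ge0}\big(ke^{-\beta s/8k^2}\big)^r\le2(2sk+1).
\]
For a general $B$, cut it into intervals of this size and use submultiplicativity. This proves (\ref{EB}). $\square$

\medskip
\textit{Proof of Lemma \ref{l:kms}.}
Work in an eigenbasis of $\mathcal H$. Let $p_i$ be the eigenvalues of the density matrix, and put $\alpha_{ij}=\log(p_i/p_j)$. Then
\begin{gather*}
\mathcal C(X)=\sum_{i,j}|X_{ij}|^2(p_i-p_j)\alpha_{ij},\\
\la X[\mathcal H,A]\ra-\la[X,A]\ra=\sum_{i,j}X_{ij}A_{ji}\,(p_i\alpha_{ij}-p_i+p_j).
\end{gather*}
The inequalities $1-e^{-\alpha}\le\alpha\le e^\alpha-1$ show that the last bracket lies between $0$ and $(p_i-p_j)\alpha_{ij}$. So (\ref{kms}) follows from the Cauchy--Schwarz inequality.

For (\ref{duh}), expand $e^{-\mathcal H+V'}$ in the Dyson series. By H\"older's inequality for traces, the terms of order at least two contribute at most $\|X\|\|V'\|^2$. The first order term is
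\[
\sum_{i,j}X_{ij}V'_{ji}\int_0^1p_i^{1-u}p_j^u\,du .
\]
It differs from $\la XV'\ra$ by at most
\[
\sum_{i,j}|X_{ij}V'_{ji}|\,|p_i-p_j|
\le\Big(\sum_{i,j}|X_{ij}|^2\frac{(p_i-p_j)^2}{p_i+p_j}\Big)^{1/2}\sqrt2\,\|V'\| .
\]
It remains to use $|p_i-p_j|\le(p_i+p_j)|\alpha_{ij}|$. $\square$

\medskip
\textit{Proof of Proposition \ref{p:dec}.}
Let $\Lambda$ be finite and $x<u$. By rotation invariance, $\la\bS_x\cdot\bS_u\ra=\frac32\la S_x^+S_u^-\ra$. Let $\phi$ have slope $\gamma\in(0,1]$ on $[x,u]$ and be constant on either side of it. Put $D=\exp\sum_z\phi_zS_z^3$. Then
\[
DS_x^+S_u^-D^{-1}=e^{-\gamma(u-x)}S_x^+S_u^-,\qquad DH_\Lambda D^{-1}=H_\Lambda+H'+iH'',
\]
where $H',H''$ are Hermitian and $\|H'\|\le C\gamma^2(u-x)$. The Trotter formula and H\"older's inequality give
\[
|\la S_x^+S_u^-\ra|\le C\exp\{-(\gamma-C\beta\gamma^2)(u-x)\}.
\]
Take $\gamma=c/\beta$ with a small $c$. The bound is uniform in $\Lambda$, so it also holds on $\mathbb Z$. $\square$

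\end{document}
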